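\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\LE}{\mathcal E}\newcommand{\LI}{\mathcal I}\newcommand{\LB}{\mathcal B}
\newcommand{\LF}{\mathcal F}\newcommand{\LZ}{\mathcal Z}\newcommand{\LH}{\mathcal H}
\newcommand{\LP}{\mathcal P}
\newcommand{\ii}{\mathrm i}\newcommand{\ee}{\mathrm e}\newcommand{\ud}{\mathrm d}
\newcommand{\db}{\bar\partial}\newcommand{\eps}{\epsilon}\newcommand{\bs}{\boldsymbol}
\newcommand{\CLE}{\mathrm{CLE}}\newcommand{\SLE}{\mathrm{SLE}}
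\newcommand{\SU}{\mathrm{SU}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CR}{\mathrm{CR}}\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\inte}{int}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{CLE$_4$ and non-abelian Dirichlet energy:\\
Wilson loops, tau functions and four-state Potts correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We weight each loop of the nested conformal loop ensemble $\CLE_4$ by the normalized trace of its holonomy for an $\SU(2)$ connection. For smooth connections, flat or not, we prove that the expected weight is the exponential of minus a Wess--Zumino--Witten energy. By concentrating the curvature at $n$ points, we show that the renormalized loop correlators with unitary monodromy are Jimbo--Miwa--Ueno tau functions. An identity of this kind was previously known for unipotent local monodromy, where no renormalization occurs. As an application, we express all multipoint spin correlations of the continuum four-state Potts model with free boundary conditions as finite sums of tau functions.
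\end{abstract}

\tableofcontents

\section{Introduction}
The loops of $\CLE_4$ are level lines of the Gaussian free field (GFF), and many partition functions at $\kappa=4$ are exponentials of Dirichlet energies~\cite{Dub09}. Huang, Liu and Wu~\cite{HLW} recently used this to find the probability that GFF level lines cross an annulus with prescribed winding. The Belavin--Polyakov--Zamolodchikov (BPZ) equations do not single out the answer there. Their idea is to build the right solution from the energy of a multivalued harmonic function, to prove that the associated martingale is bounded, and to read off the topology from its terminal value. A harmonic function only detects the homology of the curves. In this article, we carry out the same plan with a non-abelian energy, which detects homotopy, and we use it to compute multipoint correlation functions of $\CLE_4$.

\paragraph*{Nested CLE$_4$.}
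Let $D\subsetneq\C$ be simply connected, with Green's function $G_D(z,w)\sim-\log|z-w|$ and conformal radius $\CR(z,D)$. We write $\U$ for the unit disc and $\HH$ for the upper half-plane. Let $\Gamma$ be a nested $\CLE_4$ in $D$. Its outermost loops have generation one. For $\ell\in\Gamma$, we denote by $\inte\ell$ the domain surrounded by $\ell$, and we set $\CR(z,\ell)=\CR(z,\inte\ell)$.

\paragraph*{Loop correlators.}
Fix distinct points $\bs z=(z_1,\dots,z_n)$ in $D$ and a representation $\rho$ of $\pi_1(D\setminus\bs z)$ in $\SL_2(\C)$. Following Kenyon~\cite{Ken}, consider
\begin{equation}\label{eqn::correlator}
\E\Big[\prod_{\ell\in\Gamma}\tfrac12\tr\rho(\ell)\Big].
\end{equation}
Infinitely many loops surround each $z_j$, so the product degenerates unless the monodromy around each $z_j$ is unipotent. In the unipotent case, Dub\'edat~\cite{Dub19} identified~\eqref{eqn::correlator} with an isomonodromic tau function for $\rho$ near the trivial representation, and the smallness condition was removed in~\cite{BC,BW}. The marked points then have scaling dimension zero. Fields of positive dimension, such as the Potts spins, correspond to non-unipotent monodromy. This is the case we treat. Our results are the following.
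\begin{itemize}
\item We compute the analogue of~\eqref{eqn::correlator} for smooth $\SU(2)$ connections with curvature (Theorem~\ref{thm::wilson}).
\item For every $n$ and every unitary $\rho$ with no local monodromy equal to $-\Id$, we show that~\eqref{eqn::correlator} has a renormalized limit. It is a tau function, with an explicit constant (Theorem~\ref{thm::tau}).
\item We deduce a formula for all mixed spin correlations of the four-state Potts model (Theorem~\ref{thm::potts}).
\end{itemize}

Earlier exact results on fields of positive dimension concern few points or commuting monodromy. Three-point functions on the sphere are computed in~\cite{ACSW}. Aru and Lupu~\cite{AL} obtain two-point functions of $\CLE_4$ gaskets in a domain, and disc two-point functions of $\CLE$ are studied further in~\cite{JSW,CJSW}. Chen and Xia~\cite{CX} find the full-plane $n$-point functions of a single $\pm1$-valued component of the four-state Potts spin. The existence and conformal covariance of all Potts correlations are proved in~\cite{ADHLM}, without a formula. See also~\cite{DKP} for $\SLE_4$ martingales built from irregular isomonodromic systems. We are not aware of an earlier formula for curved non-abelian connections, or for $n\ge3$ points in a domain with non-commuting, non-unipotent monodromy.

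\subsection{Non-abelian energy and Wilson loops}

\paragraph*{Connections.}
A connection is a smooth $\mathfrak{su}(2)$-valued one-form $A=a\,\ud\bar z-a^*\ud z$. Its curvature $F$ and curvature measure $\mu_A$ are
\[
F=\ud A+A\wedge A=K\,\ud z\wedge\ud\bar z,\qquad K=\partial a+\db a^*+[a,a^*],\qquad \mu_A=2\|K\|\,\ud^2z,
\]
where $\|\cdot\|$ is the operator norm. The holonomy along a smooth path $\gamma$ is $\Hol_A(\gamma)=P(1)$, where $P'=PA(\gamma')$ and $P(0)=\Id$. For a closed path we set $w_A(\gamma)=\frac12\tr\Hol_A(\gamma)\in[-1,1]$. For a Jordan loop $\ell\subset D$, we take a conformal map $\psi:\U\to\inte\ell$ and define
\begin{equation}\label{eqn::w_def}
w_A(\ell)=\lim_{s\uparrow1}w_A\big(\psi(s\,\partial\U)\big).
\end{equation}
The limit exists and does not depend on $\psi$, see Section~\ref{subsec::holonomy}.

\paragraph*{Energy.}
Let $\LH$ be the set of positive Hermitian $2\times2$ matrices of determinant one, a model of hyperbolic three-space. For a map $H$ into $\LH$, we introduce coordinates $(\phi,v)\in\R\times\C$ and the energy $\LE$ by
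\begin{equation}\label{eqn::energy_def}
H=\begin{pmatrix}\ee^{\phi}+\ee^{-\phi}|v|^2&\ee^{-\phi}v\\ \ee^{-\phi}\bar v&\ee^{-\phi}\end{pmatrix},\qquad
\LE(H)=\frac1\pi\int\Big(|\db\phi|^2+\ee^{-2\phi}|\db v|^2\Big)\ud^2z .
\end{equation}
This is the Wess--Zumino--Witten action with target $\LH$, see~\cite{GK,GKR}. When $v=0$, it is the Dirichlet energy $\frac1{4\pi}\int|\nabla\phi|^2$.

If $A$ is smooth on $\overline\U$, then there is a unique smooth $h:\overline\U\to\SL_2(\C)$ such that
\begin{equation}\label{eqn::frame}
h^{-1}\db h=a,\qquad h(\partial\U)\subset\SU(2),\qquad h(1)=\Id,
\end{equation}
see Lemma~\ref{lem::frame}. We call $h$ the \emph{frame} of $A$, and we set
\[
S_\U(A)=\LE(hh^*).
\]
For a connection on a general $D$, we take a conformal map $\psi:\U\to D$ and let $S_D(A)$ be the limit, as $s\uparrow1$, of $S_\U$ of the pull-back of $A$ by $z\mapsto\psi(sz)$. By Proposition~\ref{prop::dirichlet}, the limit is increasing and does not depend on $\psi$.

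\begin{theorem}[Wilson loops]\label{thm::wilson}
Let $A$ be a connection on $D$ with $\iint G_D\,\ud\mu_A\ud\mu_A<\infty$. Then the product below converges absolutely almost surely, and
\begin{equation}\label{eqn::wilson}
\E\Big[\prod_{\ell\in\Gamma}w_A(\ell)\Big]=\exp\big(-S_D(A)\big).
\end{equation}
\end{theorem}

For diagonal $A$, this is the characteristic function of the GFF. In general, the right-hand side is a version with boundary of the Polyakov--Wiegmann expression for a Dirac determinant~\cite{PW}. Thus~\eqref{eqn::wilson} is a form of Witten's non-abelian bosonization~\cite{Wit} for $\CLE_4$. A relation between $\SLE$ and Wess--Zumino--Witten models was proposed in the physics literature in~\cite{BGLW}.

\subsection{Tau functions}
Let $\rho:\pi_1(D\setminus\bs z)\to\SU(2)$ be a representation whose monodromy around $z_j$ has eigenvalues $\ee^{\pm2\pi\ii\theta_j}$ with $\theta_j\in[0,1/2)$. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$, and set $c_\chi=\exp(-\int_0^1\chi(s)^2\ud s/s)$.

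\paragraph*{Regularized energy.}
Take radii $\bs r=(r_1,\dots,r_n)$ such that the closed discs $\overline B(z_j,r_j)$ are disjoint and contained in $D$. Let $A_{\bs r}$ be a connection that is flat with holonomy $\rho$ outside these discs and satisfies
\begin{equation}\label{eqn::smeared}
A_{\bs r}=\ii\theta_j\sigma_3\,\chi(|z-z_j|/r_j)\,\ud\arg(z-z_j)\qquad\text{near }\overline B(z_j,r_j).
\end{equation}
We define
\begin{equation}\label{eqn::tau_def}
\tau_D(\bs z;\rho)=\exp\big(-S_D(A_{\bs r})\big)\prod_{j=1}^n(c_\chi r_j)^{-2\theta_j^2}.
\end{equation}

\begin{proposition}[Isomonodromy]\label{prop::JMU}
The function $\tau_D$ does not depend on $\bs r$ or $\chi$, and has the following properties.
\begin{itemize}
\item For a conformal map $f$ on $D$, we have $\tau_D(\bs z;\rho)=\prod_j|f'(z_j)|^{2\theta_j^2}\,\tau_{f(D)}(f(\bs z);\rho\circ f^{-1})$.
\item Let $D=\HH$ and $z_{n+j}=\bar z_j$. There are matrices $R_j$ with eigenvalues $\pm\theta_j$, and $R_{n+j}=-R_j^*$, such that the Fuchsian system $Y'=\sum_{j=1}^{2n}R_j(z-z_j)^{-1}Y$ is regular at infinity and has monodromy $Y\mapsto Y\rho^{-1}$ in $\HH\setminus\bs z$. When the points move with $\rho$ fixed,
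\begin{equation}\label{eqn::JMU}
\ud\log\tau_\HH=\sum_{1\le i<j\le2n}\tr(R_iR_j)\,\ud\log(z_i-z_j).
\end{equation}
\item As $z_1,\dots,z_n$ tend to distinct real points, we have $\tau_\HH(\bs z;\rho)\prod_j(2\Im z_j)^{2\theta_j^2}\to1$.
\end{itemize}
\end{proposition}

Equation~\eqref{eqn::JMU} defines the Jimbo--Miwa--Ueno tau function~\cite{JMU} up to a constant, and the last item fixes the constant. For $n=2$, it is a Painlev\'e VI tau function.

\begin{theorem}[Loop correlators]\label{thm::tau}
Let $\Gamma_\eps$ be obtained from $\Gamma$ by deleting each loop $\ell$ that surrounds exactly one marked point $z_j$ and has $\CR(z_j,\ell)\le\eps$. Then
\begin{equation}\label{eqn::tau}
\lim_{\eps\to0}\;\eps^{-2\sum_j\theta_j^2}\,\E\Big[\prod_{\ell\in\Gamma_\eps}\tfrac12\tr\rho(\ell)\Big]=\tau_D(\bs z;\rho)\prod_{j=1}^n\frac{\tan(\pi\theta_j)}{\pi\theta_j},
\end{equation}
where the quotient is read as $1$ when $\theta_j=0$.
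\end{theorem}

Let us describe the main steps of the proofs and their origin.
\begin{itemize}
\item First, we prove a Dirichlet principle for $S_D(A)$. The functional involved, its convexity and the maximum principle go back to Donaldson~\cite{Don}. The link between this action and Fuchsian systems with unitary monodromy is studied in~\cite{MT}.
\item Second, we derive a BPZ equation, which gives a martingale for the $\SLE_4(-2)$ exploration. The form of the martingale, a partition function times the trace of a transport matrix, is taken from~\cite{Dub19}. As in~\cite{HLW}, the partition function is an energy and the drift is identified through a boundary value problem. Since the energy is non-negative and the transport is unitary, our martingale is bounded by one. This bound allows us to let the number of punctures tend to infinity and reach arbitrary curvature.
\item Third, we remove the cutoff in~\eqref{eqn::tau} with a multipoint moment bound for two-valued sets of the GFF.
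\end{itemize}

\subsection{Four-state Potts model}
The \emph{gasket} of $\ell\in\Gamma$ is $\overline{\inte\ell}$ with the interiors of the loops of the next generation removed. Its \emph{depth} is the generation of $\ell$. The gasket of depth zero is defined from $D$ in the same way. Gaskets of odd depth are the continuum random clusters for $q=4$ with free boundary conditions. For a partition $\LP$ of $\{1,\dots,n\}$ without singletons, let $E^\eps(\LP)$ be the following event: for $i\neq j$, the discs $\overline B(z_i,\eps)$ and $\overline B(z_j,\eps)$ meet a common gasket of odd depth if and only if $i$ and $j$ are in the same block. Set
\begin{equation}\label{eqn::Psi}
\Psi_D(\LP;\bs z)=\lim_{\eps\to0}\eps^{-n/8}\,\PP[E^\eps(\LP)].
\end{equation}

Identify the four Potts states with $(\Z/2\Z)^2$, and let $\omega_1,\omega_2,\omega_3$ be the non-trivial characters of this group. Fix labels $\alpha_1,\dots,\alpha_n\in\{1,2,3\}$. A set of indices is \emph{neutral} if the product of its characters $\omega_{\alpha_j}$ is trivial, and a partition is neutral if all its blocks are. Let $\gamma_1,\dots,\gamma_n$ be standard generators of $\pi_1(D\setminus\bs z)$, so that $\gamma_1\cdots\gamma_n$ is parallel to $\partial D$. For $\bs e\in\{\pm1\}^n$, define $\rho_{\bs e}(\gamma_j)=\ii e_j\sigma_{\alpha_j}$.

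\begin{theorem}[Spin correlations]\label{thm::potts}
The limits~\eqref{eqn::Psi} exist, and there is a universal constant $c_*\in(0,\infty)$ such that
\begin{equation}\label{eqn::potts}
\sum_{\LP\text{ neutral}}\Psi_D(\LP;\bs z)=\Big(\frac{c_*}2\Big)^n\sum_{\bs e\in\{\pm1\}^n}\tfrac12\tr\rho_{\bs e}(\gamma_1\cdots\gamma_n)\;\tau_D(\bs z;\rho_{\bs e}).
\end{equation}
\end{theorem}

Let us translate this to the lattice. Consider the critical random-cluster model with $q=4$ and free boundary conditions, on subdomains of $\delta\Z^2$ converging to $D$ in the Carath\'eodory sense. According to the preprint~\cite[Corollary~1.3 and its proof]{ADHLM}, there is $\kappa(\delta)=\delta^{-1/8+o(1)}$ such that $\kappa(\delta)^n$ times the probability of the connection pattern $\LP$ converges to $\Psi_D(\LP;\bs z)$. Given this result, the Edwards--Sokal coupling shows that the critical Potts spins $\mathsf s$ satisfy
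\[
\lim_{\delta\to0}\kappa(\delta)^n\,\E\Big[\prod_{j=1}^n\omega_{\alpha_j}(\mathsf s_{z_j})\Big]=\text{right-hand side of~\eqref{eqn::potts}}.
\]
The three characters span the centered functions of one spin, so this covers all spin correlations. None of our proofs uses~\cite{ADHLM}.

The representations $\rho_{\bs e}$ are of quasi-permutation type, a class for which tau functions can be expressed through theta functions~\cite{Kor}. For $n=2$ and $\alpha_1=\alpha_2$, formula~\eqref{eqn::abelian} below reduces~\eqref{eqn::potts} to
\[
c_*^2\,\CR(z_1,D)^{-1/8}\,\CR(z_2,D)^{-1/8}\sinh\big(G_D(z_1,z_2)/4\big),
\]
in agreement with~\cite{AL}.

\paragraph*{Outline.}
Section~\ref{sec::energy} contains the deterministic analysis of the energy. In Section~\ref{sec::martingale}, we construct the martingale and find its terminal value. We prove Theorem~\ref{thm::wilson} in Section~\ref{sec::wilson}, Proposition~\ref{prop::JMU} and Theorem~\ref{thm::tau} in Section~\ref{sec::tau}, and Theorem~\ref{thm::potts} in Section~\ref{sec::potts}.

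\section{Non-abelian Dirichlet energy}\label{sec::energy}
Throughout, $U\subsetneq\C$ denotes an open set with simply connected components. We define $S_U(A)$ as the sum over the components, and we let $G_U$ vanish between different components. Koebe's growth theorem gives $|z-w|\le\CR(z,U)/(4\sinh^2(G_U(z,w)/2))$. Hence
\begin{equation}\label{eqn::koebe}
G_U(z,w)\le\big(\CR(z,U)/|z-w|\big)^{1/2},\qquad \dist(z,U^c)\le\CR(z,U)\le4\dist(z,U^c).
\end{equation}
A smooth map $Q:U\to\LH$ is \emph{admissible} if $Q=\Id$ outside a compact subset of $U$. Define
\begin{align}
\LI_A(Q)&=\LE(Q)+\frac1\pi\int\tr\Big(a\,\partial Q\,Q^{-1}+a^*Q^{-1}\db Q+aQa^*Q^{-1}-aa^*\Big)\ud^2z,\label{eqn::I_def}\\
u_{U,A}(z)&=\frac1\pi\int G_U(z,w)\,\mu_A(\ud w).\notag
\end{align}
A gauge transformation is a smooth map $g$ into $\SU(2)$. It acts by $A^g=g^{-1}Ag+g^{-1}\ud g$, and it preserves $w_A$ and $\mu_A$.

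\begin{proposition}[Dirichlet principle]\label{prop::dirichlet}
We have
\begin{equation}\label{eqn::dirichlet}
S_U(A)=\sup\{-\LI_A(Q):Q\text{ admissible in }U\},
\end{equation}
and the supremum can be restricted to those $Q$ with $\|\log Q\|\le u_{U,A}$. The quantity $S_U(A)$ is conformally invariant, gauge invariant and increasing in $U$. Moreover,
\begin{equation}\label{eqn::S_bound}
0\le S_U(A)\le\frac1{\pi^2}\iint G_U\,\ud\mu_A\,\ud\mu_A .
\end{equation}
\end{proposition}

We collect facts on holonomy in Section~\ref{subsec::holonomy}, prove Proposition~\ref{prop::dirichlet} in Section~\ref{subsec::dirichlet}, and study the dependence of $S_U(A)$ on $U$ and $A$ in Section~\ref{subsec::variation}.

\subsection{Preliminaries: holonomy}\label{subsec::holonomy}
The following form of the non-abelian Stokes formula is classical.
\begin{lemma}\label{lem::homotopy}
Let $(f_s)_{s\in[0,1]}$ be a $C^1$ family of smooth maps from a curve or a planar domain into $U$. Let $g_s(x)$ be the holonomy of $A$ along $(f_{s'}(x))_{0\le s'\le s}$. Then
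\begin{equation}\label{eqn::homotopy}
(f_1^*A)^{g_1^{-1}}-f_0^*A=\int_0^1g_s\,F(\partial_sf_s,\ud f_s)\,g_s^{-1}\,\ud s .
\end{equation}
\end{lemma}
\begin{proof}
Pull back $A$ by $(x,s)\mapsto f_s(x)$ and apply the gauge transformation $g_s(x)^{-1}$. The result has no $\ud s$ component. Its $s$-derivative is therefore its curvature contracted with $\partial_s$.
\end{proof}

We record two consequences.
\begin{itemize}
\item Unitary holonomy is $1$-Lipschitz with respect to the $L^1$ norm of the connection along the path. Let $\gamma,\gamma'$ be nested smooth Jordan curves. Sweeping out the annulus between them, we get
\begin{equation}\label{eqn::annulus}
|w_A(\gamma)-w_A(\gamma')|\le\mu_A(\text{annulus between }\gamma\text{ and }\gamma').
\end{equation}
Thus~\eqref{eqn::w_def} is well defined, and~\eqref{eqn::annulus} remains true when the outer curve is any Jordan loop. Likewise $\|\Hol_A(\gamma)-\Id\|\le\mu_A(\inte\gamma)$. As $1-\frac12\tr M=\frac12\|M-\Id\|^2$ on $\SU(2)$, we obtain
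\begin{equation}\label{eqn::small_loops}
0\le1-w_A(\ell)\le\tfrac12\mu_A(\inte\ell)^2 .
\end{equation}
\item Suppose $F$ has compact support in $\U$. Take radial maps $f_s$ that fix a disc containing $\supp F$ and push the remaining annulus inwards. The right-hand side of~\eqref{eqn::homotopy} vanishes, so $A$ is gauge equivalent to a connection that is smooth on $\overline\U$. When the curvature has compact support, we always use such a gauge.
\end{itemize}

\subsection{Proof of Proposition~\ref{prop::dirichlet}}\label{subsec::dirichlet}
For a map $H$ into $\LH$, we write $J=\partial H\,H^{-1}$. The next lemma is a direct calculation, given in Appendix~\ref{app::calculation}.

\begin{lemma}\label{lem::calculus}
Assume that all maps below are smooth on $\overline\U$.
\begin{itemize}
\item For a variation $\dot H$ that vanishes on $\partial\U$, we have
\begin{equation}\label{eqn::first_variation}
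\dot\LE=-\frac1\pi\int\tr\big(\dot HH^{-1}\,\db J\big)\,\ud^2z .
\end{equation}
\item Let $h$ take values in $\SL_2(\C)$, and put $a=h^{-1}\db h$ and $H=hh^*$. With $\phi$ as in~\eqref{eqn::energy_def}, we have
\begin{equation}\label{eqn::curvature}
\db J=hKh^{-1},\qquad \Delta\phi\le4\|K\| .
\end{equation}
\item For such $h$, and for $Q:\overline\U\to\LH$ equal to $\Id$ on $\partial\U$, we have the Polyakov--Wiegmann identity
\begin{equation}\label{eqn::PW}
\LE(hQh^*)-\LE(hh^*)=\LI_A(Q).
\end{equation}
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem::frame}
If $A$ is smooth on $\overline\U$, then~\eqref{eqn::frame} has a unique smooth solution. For every $k$, the solution $h\in C^{k+1,1/2}$ depends smoothly on $a\in C^{k,1/2}$.
\end{lemma}
\begin{proof}
Extend $a$ to a larger disc. The operator $f\mapsto\db f-fa$ on row vectors defines a holomorphic vector bundle, and such bundles on a disc are trivial. This gives an invertible $h_0$ with $h_0^{-1}\db h_0=a$. By~\cite[Theorem~8.1.1]{PS}, every smooth loop in $\mathrm{GL}_2(\C)$ is the product of a smooth loop that extends holomorphically and invertibly to $\U$ and a smooth unitary loop. Hence there is a holomorphic invertible $\Phi$, smooth on $\overline\U$, such that $h=\Phi h_0$ is unitary on $\partial\U$ and $h(1)=\Id$. The function $\det h$ is holomorphic, has no zeros and has modulus one on $\partial\U$, so it equals $1$. If $\tilde h$ is another solution, then $\tilde hh^{-1}$ extends holomorphically to the sphere by reflection, so it equals $\Id$.

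In terms of $\xi=\dot hh^{-1}$, the derivative of $h\mapsto h^{-1}\db h$ is $\xi\mapsto h^{-1}(\db\xi)h$. It acts on $\mathfrak{sl}_2(\C)$-valued functions with $\xi(\partial\U)\subset\mathfrak{su}(2)$ and $\xi(1)=0$. In a basis of $\mathfrak{su}(2)$, inverting it amounts to three scalar Schwarz problems, so it is an isomorphism from $C^{k+1,1/2}$ onto $C^{k,1/2}$. The inverse function theorem gives the last claim.
\end{proof}

\begin{lemma}\label{lem::max}
Let $h$ be the frame of $A$ and let $H=hh^*$.
\begin{itemize}
\item We have $\|\log H\|\le u_{\U,A}$.
\item If $A$ is flat near $\overline B(z,r)$ and $\|\log H\|\le\eps\le1$ on this disc, then $\|J(z)\|\le C\eps/r$ with $C$ universal.
\end{itemize}
\end{lemma}
\begin{proof}
By~\eqref{eqn::curvature}, the function $\log H_{22}-u_{\U,A}=-\phi-u_{\U,A}$ is subharmonic. It vanishes on $\partial\U$, so it is non-positive. The same holds with $h$ replaced by $Mh$ for any constant $M\in\SU(2)$. This proves the first item.

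Where $A$ is flat, we write locally $A=P^{-1}\ud P$ with $P\in\SU(2)$. Then
\begin{equation}\label{eqn::Y}
Y=hP^{-1}\ \text{ is holomorphic},\qquad H=YY^*,\qquad Y'=JY .
\end{equation}
Expand $Y(z+r\zeta)=\sum_kY_k\zeta^k$. The mean of $H$ on the circle $|\zeta|=1$ is $H(z)+\sum_{k\ge1}Y_kY_k^*$, so $\sum_{k\ge1}\|Y_k\|^2\le C\eps$. The first Fourier coefficient of $H$ on the circle is $Y_1Y_0^*+\sum_{k\ge1}Y_{k+1}Y_k^*$, and it is $O(\eps)$. Hence $rJ(z)=Y_1Y_0^{-1}=O(\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::dirichlet}]
First, let $U=\U$ and let $A$ be smooth on $\overline\U$, with frame $h$ and $H=hh^*$. Since $\LE\ge0$, identity~\eqref{eqn::PW} gives $-\LI_A(Q)\le\LE(H)$, with equality for $Q_0=(h^*h)^{-1}$. Take compactly supported cutoffs $0\le\vartheta\le1$ that equal $1$ at distance more than $\eps$ from $\partial\U$ and have gradient $O(1/\eps)$. As $Q_0=\Id$ on $\partial\U$, the admissible maps $Q_0^\vartheta=\exp(\vartheta\log Q_0)$ have uniformly bounded gradients. Thus $\LI_A(Q_0^\vartheta)\to\LI_A(Q_0)$ as $\eps\to0$. Moreover $\|\log Q_0^\vartheta\|\le\|\log H\|\le u_{\U,A}$. This proves~\eqref{eqn::dirichlet} with the stated restriction. Gauge invariance follows from~\eqref{eqn::PW} on replacing $(h,Q)$ by $(hg,g^{-1}Qg)$.

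Next, set $L=\log H$ and $H_t=\ee^{tL}$. By~\eqref{eqn::first_variation} and $\partial_tJ_t=H_t(\partial L)H_t^{-1}$, we have
\[
\frac{\ud}{\ud t}\LE(H_t)=\frac1\pi\int\tr(\db L\,J_t),\qquad
\frac{\ud^2}{\ud t^2}\LE(H_t)=\frac1\pi\int\tr\big((\partial L)^*H_t(\partial L)H_t^{-1}\big)\ge0 .
\]
Since $\LE(H_0)=0$, the value $\LE(H)$ is at most the derivative at $t=1$. Using $h^{-1}Lh=\log(h^*h)$, we get
\[
\LE(H)\le-\frac1\pi\int\tr\big(\log(h^*h)K\big)\le\frac1\pi\int u_{\U,A}\,\ud\mu_A,
\]
which is~\eqref{eqn::S_bound}.

Finally, $\LI_A$ is conformally invariant, and every compact subset of a simply connected $U=\psi(\U)$ lies in some $\psi(s\U)$. All the claims therefore extend to general $U$ by exhaustion and summation over components.
\end{proof}

\subsection{Continuity and deformation}\label{subsec::variation}
\begin{lemma}\label{lem::continuity}
Let $A,A'$ be smooth on $\overline\U$.
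\begin{itemize}
\item If $\|a\|_{L^2}$, $\|a'\|_{L^2}$, $\sup u_{\U,A}$ and $\sup u_{\U,A'}$ are at most $R$, then $|S_\U(A)-S_\U(A')|\le C(R)\|a-a'\|_{L^2}$.
\item Let $\eta:[0,T]\to\overline\U$ be continuous with $\eta(0)\in\partial\U$, and let $U_t=\U\setminus\eta[0,t]$. Then $S_{U_t}(A)\to S_{U_T}(A)$ as $t\uparrow T$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose $Q$ is admissible with $\|\log Q\|\le R$ and $\LI_A(Q)\le0$. Since $\int|\db v|^2=\frac14\int|\nabla v|^2$ for compactly supported $v$, we have $\LE(Q)\ge c(R)\|\nabla Q\|_{L^2}^2$. The other terms in~\eqref{eqn::I_def} are bounded by $C(R)(1+\|\nabla Q\|_{L^2})$. Hence
\begin{equation}\label{eqn::H1}
\|\nabla Q\|_{L^2}\le C(R).
\end{equation}
Consequently $|\LI_A(Q)-\LI_{A'}(Q)|\le C(R)\|a-a'\|_{L^2}$. The first item follows from Proposition~\ref{prop::dirichlet} and symmetry.

For the second item, $S_{U_t}(A)$ decreases to a limit $S_*\ge S_{U_T}(A)$. Choose $Q_t$ admissible in $U_t$ with $\LI_A(Q_t)\le0$, $\LI_A(Q_t)\to-S_*$ and $\|\log Q_t\|\le u_{U_t,A}$. By~\eqref{eqn::koebe}, we have $u_{U_t,A}\le C\dist(\cdot,U_t^c)^{1/2}$. By~\eqref{eqn::H1}, the coordinates $(\phi_t,v_t)$ of $Q_t$ converge along a subsequence, weakly in the Sobolev space $W^{1,2}$ and almost everywhere. The limit $(\phi,v)$ defines a map $Q$ and satisfies
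\[
|\phi|+|v|\le C\dist(\cdot,U_T^c)^{1/2}.
\]
Since $\ee^{-\phi_t}\db v_t$ converges weakly to $\ee^{-\phi}\db v$, we have $\LE(Q)\le\liminf\LE(Q_t)$. The other terms in~\eqref{eqn::I_def} converge. Thus $\LI_A(Q)\le-S_*$. Now replace each real coordinate $x$ of $Q$ by $\operatorname{sgn}(x)(|x|-\eps)_+$, and mollify. This gives maps that are admissible in $U_T$ and converge to $Q$ boundedly and strongly in $W^{1,2}$. Therefore $S_{U_T}(A)\ge-\LI_A(Q)\ge S_*$.
\end{proof}

We now pass to $\HH$ by a M\"obius map that sends $1$ to $\infty$, and we assume that $F$ has compact support. The function $J$ is holomorphic off $\supp F$, and it is $O(z^{-2})$ at infinity because $J\ud z$ is a smooth form. On $\R$ we have $H=\Id$, so $J=-\frac\ii2\partial_yH\in\mathfrak{su}(2)$. We extend $J$ to $\C$ by $J(\bar z)=-J(z)^*$.

\begin{lemma}\label{lem::deformation}
Let $X_t:\HH\to\C$ be a smooth vector field that is continuous in $t$ and supported in a fixed compact set. Let $A_t$ be the push-forward of $A$ by its flow, with frame $h_t$. Then
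\begin{equation}\label{eqn::deformation}
\frac{\ud}{\ud t}S_\HH(A_t)=-\frac1\pi\Re\int_\HH X_t\,\db\tr(J_t^2)\,\ud^2z .
\end{equation}
Near $\R$ we have $\dot h_th_t^{-1}=\xi_t$, where $\xi_t$ is the unique solution of
\begin{equation}\label{eqn::xi}
\db\xi_t=-X_t\,\db J_t\ \text{ in }\HH,\qquad \xi_t(\R)\subset\mathfrak{su}(2),\qquad\xi_t(\infty)=0 .
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem::frame}, the frame is $C^1$ in $t$. We drop the index $t$. Let $\lambda\in\mathfrak{su}(2)$ be the contraction of $A$ with $X$. Cartan's formula gives $\dot a=-XK-\db\lambda-[a,\lambda]$. Hence $\xi=\dot hh^{-1}+h\lambda h^{-1}$ satisfies $\db\xi=-XhKh^{-1}$, and~\eqref{eqn::xi} follows from~\eqref{eqn::curvature}. Moreover $\dot H=\xi H+H\xi^*$. By~\eqref{eqn::first_variation} and~\eqref{eqn::curvature},
\[
\frac{\ud}{\ud t}S_\HH(A_t)=-\frac2\pi\Re\int_\HH\tr(\xi\,\db J)=\frac2\pi\Re\int_\HH\tr(\db\xi\,J).
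\]
Here the boundary term $\frac1{2\ii}\int_\R\tr(\xi J)\,\ud x$ is purely imaginary, because $\xi$ and $J$ lie in $\mathfrak{su}(2)$ on $\R$. Plugging in~\eqref{eqn::xi}, we obtain~\eqref{eqn::deformation}.
\end{proof}

\section{BPZ equation and exploration martingale}\label{sec::martingale}
Let $V_k$ be the union of the interiors of the loops of generation $k$. Let $\Pi_k(A)$ be the product of $w_A(\ell)$ over the loops of generation at most $k$. In this section, we prove the following approximate form of Theorem~\ref{thm::wilson}.

\begin{proposition}\label{prop::stopped}
Suppose that $\supp F\subset\LB$, where $\LB\subset D$ is a finite union of disjoint closed discs. Then, for every $k\ge1$,
\[
\Big|\ee^{-S_D(A)}-\E\big[\Pi_k(A)\,\ee^{-S_{V_k}(A)}\big]\Big|\le2\,\PP[\LB\not\subset V_k].
\]
\end{proposition}

\subsection{Preliminaries: CLE$_4$ and its exploration}
\paragraph*{Loops.} We use the following known facts.
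\begin{itemize}
\item[(C1)] The loops are disjoint Jordan curves of zero area. In $\U$, each generation has finitely many loops of diameter larger than any given $\eps>0$~\cite{SW}.
\item[(C2)] Along the loops surrounding a fixed point $z$, the decrements of $\log\CR(z,\cdot)$ are independent. They have the law of the exit time $\mathsf T$ of a standard Brownian motion from $(-\pi,\pi)$~\cite{SSW}. Thus $\E[\ee^{-s\mathsf T}]=1/\cosh(\pi\sqrt{2s})$ for $s>-1/8$.
\item[(C3)] The expected number of loops surrounding both $z$ and $w$ is $G_D(z,w)/\pi^2$. This is the covariance identity in the Miller--Sheffield coupling with the GFF, see~\cite{ASW}.
\end{itemize}

\paragraph*{Exploration.}
Let $B$ be a standard Brownian motion, and set
\[
O_t^\eps=-\int_0^t\mathbf 1\{|B_s|>\eps\}\frac{\ud s}{B_s},\qquad O_t=\lim_{\eps\to0}O_t^\eps,\qquad W_t=O_t+2B_t .
\]
The limit is locally uniform almost surely. The symmetric $\SLE_4(-2)$ is the Loewner chain $g_t:D_t\to\HH$ given by $\partial_tg_t=2/(g_t-W_t)$. It has the following properties, see~\cite{She,SW}, \cite[Section~5]{MSW} and~\cite{Leh}.
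\begin{itemize}
\item[(E1)] The chain is generated by a continuous curve $\eta$, which can be coupled with $\Gamma$ in $\HH$ so that it enters the interior of no loop. During each excursion interval $[s,s']$ of $B$, the curve traces a loop of generation one. At times $t\in(s,s')$, it disconnects no point from $\infty$, and $g_t$ maps the inner side of $\eta[s,t]$ onto the interval between $O_t$ and $W_t$.
\item[(E2)] Let $T$ be a finite stopping time. On $\{B_T=0\}$ and given $B|_{[0,T]}$, the loops not yet traced form independent nested $\CLE_4$'s in the components of $\HH\setminus\eta[0,T]$.
\end{itemize}

\subsection{BPZ equation}
Let $A$ be a connection on $\HH$ whose curvature is supported in a compact set $\LB\subset\HH$. Let $T$ be the first time at which $\LB\not\subset D_t$. For $t<T$, consider the connection $(g_t)_*A$ on $\HH$, in a gauge that is smooth up to the boundary. Let $Y_t$ be the function~\eqref{eqn::Y} of this connection along $\R$. For $x,y\in\R$, define
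\begin{equation}\label{eqn::LZ}
\LZ(t;x,y)=\ee^{-S_{D_t}(A)}\;\tfrac12\tr\big(Y_t(x)^{-1}Y_t(y)\big).
\end{equation}
A different choice of gauge or of $P$ multiplies $Y_t$ on both sides by constant matrices, so $\LZ$ is well defined and adapted. Since $Y_t\in\SU(2)$ on $\R$ and $S\ge0$, we have
\begin{equation}\label{eqn::LZ_bound}
|\LZ|\le1 .
\end{equation}

\begin{lemma}\label{lem::BPZ}
For $t<T$, the function $\LZ$ is $C^1$ in $t$ with values in smooth functions of $(x,y)$, and
\begin{equation}\label{eqn::BPZ}
\Big(\partial_t+2\partial_x^2+\frac2{y-x}(\partial_x+\partial_y)\Big)\LZ=0\qquad\text{at }x=W_t,\ y\neq x.
\end{equation}
The process $m_t=\LZ(t;W_t,O_t)$ is a local martingale on $[0,T)$.
\end{lemma}
\begin{proof}
First, we realize the Loewner flow as a deformation. Fix $T'<T$. Let $X_t$ be $2/(z-W_t)$ times a cutoff that has compact support in $\HH$ and equals $1$ near $\bigcup_{t\le T'}g_t(\LB)$. Its flow $\psi_t$ agrees with $g_t$ on $\LB$. Consider the homotopy $g_s^{-1}\circ\psi_s\circ\psi_t^{-1}$, $0\le s\le t$, from $\psi_t^{-1}$ to $g_t^{-1}$. Each of its trajectories is either constant or disjoint from $\LB$. By~\eqref{eqn::homotopy}, the connection $(g_t)_*A$ is gauge equivalent to $A_t=(\psi_t)_*A$. Near $\R$, the connection $A_t$ does not depend on $t$, so we may take $Y_t=h_tP^{-1}$ with $P$ fixed. This gives the stated regularity.

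Next, we apply Lemma~\ref{lem::deformation}. The function $-2(J_t(z)-J_t(W_t))/(z-W_t)$ solves~\eqref{eqn::xi}. Also, the Cauchy--Pompeiu formula for the reflected function $\tr(J_t^2)$ reads $\tr(J_t(W_t)^2)=-\frac2\pi\Re\int_\HH\db\tr(J_t^2)/(z-W_t)\,\ud^2z$. Therefore
\begin{equation}\label{eqn::hadamard}
\partial_tY_t(z)=-2\,\frac{J_t(z)-J_t(W_t)}{z-W_t}\,Y_t(z),\qquad \partial_tS_{D_t}(A)=\tr\big(J_t(W_t)^2\big).
\end{equation}
Apply the three terms of~\eqref{eqn::BPZ} to $Y_t(x)^{-1}Y_t(y)$ at $x=W_t$. Each gives $Y_t(x)^{-1}MY_t(y)$, where $M$ is respectively
\[
2J_t'(x)-2\frac{J_t(y)-J_t(x)}{y-x},\qquad 2J_t(x)^2-2J_t'(x),\qquad 2\frac{J_t(y)-J_t(x)}{y-x}.
\]
The sum is $2J_t(x)^2=\tr(J_t(x)^2)\,\Id$, because $J_t$ is traceless. By~\eqref{eqn::hadamard}, it cancels the derivative of $\ee^{-S_{D_t}(A)}$. This proves~\eqref{eqn::BPZ}.

Finally, apply It\^o's formula to $\LZ(t;O_t^\eps+2B_t,O_t^\eps)$. The martingale part is $2\partial_x\LZ\,\ud B_t$, and the drift is
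\[
\partial_t\LZ+2\partial_x^2\LZ+\mathbf 1\{|B_t|>\eps\}\frac2{y-x}(\partial_x+\partial_y)\LZ .
\]
As $\LZ(t;x,x)$ does not depend on $x$, the function $(\partial_x+\partial_y)\LZ/(y-x)$ is continuous across the diagonal. By~\eqref{eqn::BPZ}, the drift therefore tends to zero as $\eps\to0$, for almost every $t$ and boundedly on compact subsets of $[0,T)$. After localization, the stochastic integrals converge as well. Hence $\ud m_t=2\partial_x\LZ\,\ud B_t$.
\end{proof}

\subsection{Terminal value: proof of Proposition~\ref{prop::stopped}}
The loops traced by $\eta$ have non-empty interior. We may thus fix $z_0\in\HH$ and $t_0,p_0>0$ such that $\eta$ completes a loop around $z_0$ before time $t_0$ with probability $p_0$. Let $T_*$ be the minimum of $T$ and the first zero of $B$ after $t_0$. By Lemma~\ref{lem::BPZ} and~\eqref{eqn::LZ_bound}, the limit $m_*=\lim_{t\uparrow T_*}m_t$ exists, and
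\begin{equation}\label{eqn::optional}
|m_*|\le1,\qquad \E[m_*]=\ee^{-S_\HH(A)} .
\end{equation}

\begin{lemma}\label{lem::terminal}
On the event $\{\eta[0,T_*]\cap\LB=\emptyset\}$, we have $B_{T_*}=0$ and
\[
m_*=\exp\big(-S_{\HH\setminus\eta[0,T_*]}(A)\big)\prod_{\ell\text{ traced by time }T_*}w_A(\ell).
\]
\end{lemma}
\begin{proof}
If $T_*=T$, then a point of $\LB$ is disconnected at time $T$, so $B_T=0$ by (E1). Thus $B_{T_*}=0$ in all cases. Loops completed before $T$ enclose no curvature and have weight one. Components cut off before $T$ have zero energy, by~\eqref{eqn::S_bound}. This settles the case $T_*<T$.

Assume $T_*=T$. By Lemma~\ref{lem::continuity}, we have $S_{D_t}(A)\to S_{\HH\setminus\eta[0,T]}(A)$ as $t\uparrow T$. If $T$ is a limit from the left of zeros of $B$, then no loop is completed at time $T$, and the trace factor in~\eqref{eqn::LZ} equals one at these zeros. The claim follows in this case. Otherwise, $T$ ends an excursion $[s,T]$ that traces a loop $\ell$, and we must show
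\begin{equation}\label{eqn::trace_limit}
\tfrac12\tr\big(Y_t(W_t)^{-1}Y_t(O_t)\big)\to w_A(\ell)\qquad\text{as }t\uparrow T .
\end{equation}
Map $D_t$ conformally onto the strip $\Sigma=\{0<\Im z<\pi\}$, sending the inner side of $\eta[s,t]$ onto $\R$. Transport $A$, $H_t$, the form $J_t\,\ud z$ and the set $\LB$ to $\Sigma$. We make three observations.
\begin{itemize}
\item The harmonic measure of the inner side is $1-\Im z/\pi$. A Brownian motion in $D_t$ that avoids $\eta[t,T]$ exits through this side if and only if it starts inside $\ell$. The diameter of $\eta[t,T]$ tends to zero. Hence the image of any compact subset of $\inte\ell$ approaches $\R$ uniformly, and the image of $\LB\setminus\inte\ell$ approaches $\R+\ii\pi$ uniformly. In particular, $\eps_t=\sup_{w\in\LB}\sin(\Im w)\to0$.
\item If $|\Im z-\pi/2|\le\pi/8$ and $|\Im w-\pi/2|\ge\pi/4$, then $G_\Sigma(z,w)\le C\sin(\Im w)\,\ee^{-|\Re(z-w)|}$. For $t$ close to $T$, the two items of Lemma~\ref{lem::max} therefore give
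\[
\int_\R\|J_t(x+\ii\pi/2)\|\,\ud x\le C\eps_t\int_\R\int\ee^{-|x-\Re w|}\mu_A(\ud w)\,\ud x\le C\eps_t\,\mu_A(\LB)\to0 .
\]
So the holonomy of $-J_t\,\ud z$ along the middle line of $\Sigma$ tends to $\Id$.
\item We have $-J\,\ud z=hAh^{-1}-\ud h\,h^{-1}$, so $-J_t\,\ud z$ and $A$ have conjugate holonomies around closed curves. Fix a smooth Jordan curve $\gamma\subset\inte\ell$ that surrounds $\LB\cap\inte\ell$. By~\eqref{eqn::annulus}, we have $w_A(\gamma)=w_A(\ell)$. For $t$ close to $T$, the first observation shows that $\gamma$ is homotopic, in the complement of $\LB$, to the boundary of the lower half of $\Sigma$.
\end{itemize}
The holonomy of $-J_t\,\ud z$ along $\R\subset\partial\Sigma$ is the unitary matrix $(Y_t(O_t)Y_t(W_t)^{-1})^{\pm1}$. Combining the last two observations, we obtain~\eqref{eqn::trace_limit}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::stopped}]
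We explore $\Gamma$ in steps. Let $V$ be the complement in $D$ of the curves explored so far. The depth of a component of $V$ is the number of traced loops that surround it. Set
\[
N=\ee^{-S_V(A)}\prod_{\ell\text{ traced}}w_A(\ell).
\]
As long as some component $U$ of depth less than $k$ meets $\LB$, we map $U$ onto $\HH$, sending a point of $\LB$ to $z_0$, and run $\eta$ up to $T_*$. In $N$, we replace the factor $\ee^{-S_U(A)}$ by $m_*$. If the curve hits $\LB$, we stop. Otherwise, Lemma~\ref{lem::terminal} shows that $N$ keeps the displayed form, and (E2) allows us to continue. By~\eqref{eqn::optional}, the successive values of $N$ form a martingale bounded by one.

Let us check that the procedure ends. Consider the number of components of $V$ that meet $\LB$, plus the sum of the depths of the discs of $\LB$. This integer is non-decreasing and bounded. At each step, with conditional probability $p_0$, the unstopped curve completes a loop around $z_0$ before $t_0$. On this event $T_*=T$. At time $T$, either the curve hits $\LB$, or the loop around $z_0$ closes, or another disc is separated from $z_0$. Thus we stop or the integer increases. So the number of steps is finite almost surely, and the final value $N_\infty$ has mean $\ee^{-S_D(A)}$.

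By (E1), the explored curves do not enter $V_k$. On the event $\{\LB\subset V_k\}$, they therefore never hit $\LB$. At the end, each disc then lies inside a traced loop of generation $k$, and the untraced loops of generation at most $k$ enclose no curvature. Hence $N_\infty=\Pi_k(A)\ee^{-S_{V_k}(A)}$ on this event. Both quantities are bounded by one, which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm::wilson}}\label{sec::wilson}
We move the curvature into discs so small that the first $k$ generations are unlikely to meet them. This costs little energy, because the self-energy of a disc is only logarithmic in its radius.

\begin{lemma}\label{lem::approx}
Let $A$ be a connection on $\C$ with compact support. For small $\delta>0$, let $\Lambda$ be a translate of $\delta\Z^2$, let $r=\delta^{40}$, and let $\LB^\delta=\bigcup_{p\in\Lambda}\overline B(p,r)$. There is a connection $A^\delta$ such that
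\begin{equation}\label{eqn::approx}
\|A^\delta-A\|(z)\le\frac{C\delta^2}{\max(r,\dist(z,\Lambda))},\qquad \mu_{A^\delta}\le\frac{C\delta^2}{r^2}\,\mathbf 1_{\LB^\delta}\,\ud^2z,
\end{equation}
where $C$ depends only on $A$.
\end{lemma}
\begin{proof}
We first construct a smooth $f:\C\to\C$ with $|f(z)-z|\le C\delta$ and $|\nabla f|\le C\delta/\max(r,\dist(z,\Lambda))$, whose differential has rank at most one outside $\LB^\delta$. Rescale so that $\Lambda=(\frac12,\frac12)+\Z^2$ and the discs have radius $r'=r/\delta$. Let $q:\R\to\R$ be smooth, with $q(x+1)=q(x)+1$ and $q=0$ on $[-\frac14,\frac14]$. The map $(x,y)\mapsto(q(x),q(y))$ has rank at most one outside the discs $B(p,0.4)$. We precompose it with a diffeomorphism that is the identity outside the discs $B(p,0.45)$, is radial in them, maps $B(p,r')$ linearly onto $B(p,0.4)$, and has gradient $O(1/\max(r',|z-p|))$. This gives $f$.

Now apply Lemma~\ref{lem::homotopy} to $f_s(z)=(1-s)z+sf(z)$, and set $A^\delta=(f^*A)^{g_1^{-1}}$. The first bound follows from~\eqref{eqn::homotopy}. The second holds because the curvature of $A^\delta$ is conjugate to $f^*F$.
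\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::wilson}]
By conformal invariance, we take $D=\U$. By (C3),
\begin{equation}\label{eqn::summable}
\E\Big[\sum_{\ell\in\Gamma}\mu_A(\inte\ell)^2\Big]=\frac1{\pi^2}\iint G_\U\,\ud\mu_A\ud\mu_A<\infty .
\end{equation}
Together with~\eqref{eqn::small_loops}, this gives the absolute convergence of the product.
\medbreak
First, suppose that $A$ is smooth on $\overline\U$, and extend it to $\C$ with compact support. A uniformly random translate of $\delta\Z^2$ has on average $O(\delta)$ points within distance $\delta^3$ of $\partial\U$, so we can choose $\Lambda$ with no such point. Fix $k$, and apply Proposition~\ref{prop::stopped} to $A^\delta$ and $\LB=\LB^\delta\cap\U$. By~\eqref{eqn::approx}, the $\mu_{A^\delta}$-mass of any set is at most $C$ times the area of its $2\delta$-neighborhood. We examine the four terms in Proposition~\ref{prop::stopped} as $\delta\to0$.
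\begin{itemize}
\item By~\eqref{eqn::approx}, we have $\|a^\delta-a\|_{L^2(\U)}^2=O(\delta^2\log(1/\delta))$, and $u_{\U,A^\delta}$ is uniformly bounded. Lemma~\ref{lem::continuity} gives $S_\U(A^\delta)\to S_\U(A)$.
\item If $\overline B(p,r)\not\subset V_k$, then $\CR(p,V_k)\le4r$. By (C2) and Markov's inequality,
\[
\PP[\LB\not\subset V_k]\le C\delta^{-2}\,(4r/\delta^3)^{1/16}\,\E[\ee^{\mathsf T/16}]^k\to0 .
\]
\item We bound $S_{V_k}(A^\delta)$ by~\eqref{eqn::S_bound}. For two points in the same disc, we use $G_{V_k}\le G_\U$. For points in different discs, we use~\eqref{eqn::koebe} and (C2). With $c=\E[\ee^{-\mathsf T/2}]<1$ and $C$ independent of $k$ and $\delta$, this gives
\[
\E[S_{V_k}(A^\delta)]\le C\delta^2\log(1/\delta)+Cc^k .
\]
\item We claim that $\Pi_k(A^\delta)\to\Pi_k(A)$ almost surely. For a smooth Jordan curve $\gamma$, the bound~\eqref{eqn::approx} gives $\int_\gamma\|A^\delta-A\|=O(\delta\log(1/\delta))$, so $w_{A^\delta}(\gamma)\to w_A(\gamma)$. For $\ell\in\Gamma$, choose $\gamma\subset\inte\ell$ such that the closed annulus between $\gamma$ and $\ell$ has small area. This is possible by (C1). Then~\eqref{eqn::annulus} shows that $w_{A^\delta}(\ell)\to w_A(\ell)$. Only finitely many loops of generation at most $k$ have diameter larger than $\eps$. The sum of $1-w_{A^\delta}(\ell)$ over the others is at most $Ck(\eps+\delta)^2$, by~\eqref{eqn::small_loops} and because loops of one generation have disjoint interiors. The same bound holds for $A$. This proves the claim.
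\end{itemize}
Combining these, we get $|\ee^{-S_\U(A)}-\E[\Pi_k(A)]|\le Cc^k$. Letting $k\to\infty$, we obtain~\eqref{eqn::wilson}.
\medbreak
Next, let $A$ be general, and let $A_s$ be its pull-back by $z\mapsto sz$. As $s\uparrow1$, we have $S_\U(A_s)\to S_\U(A)$, and $A_s\to A$ smoothly on compact sets. Hence $w_{A_s}(\ell)\to w_A(\ell)$ and $\mu_{A_s}(\inte\ell)\to\mu_A(\inte\ell)$ for each loop. The right-hand side of~\eqref{eqn::summable} for $A_s$ is $\pi^{-2}\iint G_{s\U}\,\ud\mu_A\ud\mu_A$, which converges to its value for $A$. By~\eqref{eqn::small_loops} and generalized dominated convergence, $\E[\sum_\ell|w_{A_s}(\ell)-w_A(\ell)|]\to0$. Thus~\eqref{eqn::wilson} passes to the limit.
\end{proof}

\section{Correlators with unitary monodromy}\label{sec::tau}

\subsection{Regularized energy: proof of Proposition~\ref{prop::JMU}}
The flat bundle with holonomy $\rho$ has a trivialization near each $z_j$ in which the connection is $\ii\theta_j\sigma_3\,\ud\arg(z-z_j)$. These trivializations extend to a global one, as $\SU(2)$ is connected and simply connected. Hence $A_{\bs r}$ exists. A gauge equivalence between two choices outside the discs is, around each disc, a constant that commutes with $\theta_j\sigma_3$, because $\theta_j<1/2$. It thus extends to the discs, and $A_{\bs r}$ is unique up to gauge.

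\begin{proof}[Proof of Proposition~\ref{prop::JMU}]
The conformal covariance will follow from Proposition~\ref{prop::representation}, whose proof does not use it. We prove the other claims.

First, we vary the regularization. Let $\phi_j$ be the radial function of $s=|z-z_j|$ with derivative $-2\theta_j\chi(s/r_j)/s$ that equals $-2\theta_j\log s$ for $s\ge r_j$. By~\eqref{eqn::smeared}, we have $a=\frac12\sigma_3\db\phi_j$ near the $j$-th disc. There the frame, transported from $\U$ to $D$, has the form
\begin{equation}\label{eqn::local_frame}
h=\Phi_j\,\ee^{\phi_j\sigma_3/2},\qquad\Phi_j\text{ holomorphic}.
\end{equation}
Suppose that we change $(r_j,\chi)$ to $(\tilde r_j,\tilde\chi)$, so that $\phi_j$ becomes $\tilde\phi_j$. Making this substitution in~\eqref{eqn::local_frame}, and leaving $h$ unchanged elsewhere, gives the frame of the new connection. By~\eqref{eqn::PW} with $Q=\ee^{(\tilde\phi_j-\phi_j)\sigma_3}$, the energy changes by
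\[
\frac1{4\pi}\int\big(|\nabla\tilde\phi_j|^2-|\nabla\phi_j|^2\big)=2\theta_j^2\log\frac{c_\chi r_j}{c_{\tilde\chi}\tilde r_j}.
\]
Thus~\eqref{eqn::tau_def} does not depend on $\bs r$ or $\chi$.

We also record the diagonal case. If the monodromies are $\ee^{2\pi\ii e_j\theta_j\sigma_3}$ with $e_j=\pm1$, then we can take $H=\ee^{\phi\sigma_3}$ with $\phi=\sum_je_j\big(\phi_j+2\theta_jG_D(z_j,\cdot)+2\theta_j\log|\cdot-z_j|\big)$. Green's formula and the mean value property give
\begin{equation}\label{eqn::abelian}
\tau_D(\bs z;\rho)=\prod_j\CR(z_j,D)^{-2\theta_j^2}\,\exp\Big(-4\sum_{i<j}e_ie_j\theta_i\theta_jG_D(z_i,z_j)\Big).
\end{equation}
In particular, this applies to every $\rho$ when $n=1$.
\medbreak
Second, let $D=\HH$. By~\eqref{eqn::local_frame}, just outside the $j$-th disc we have $J=\Phi_j'\Phi_j^{-1}-\theta_j\Phi_j\sigma_3\Phi_j^{-1}/(z-z_j)$. By reflection and Liouville's theorem, $J$ agrees outside the discs with
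\[
\mathcal J(z)=\sum_{j=1}^{2n}\frac{R_j}{z-z_j}=O(z^{-2}),\qquad R_j=-\theta_j\Phi_j(z_j)\sigma_3\Phi_j(z_j)^{-1},\quad R_{n+j}=-R_j^*\quad(j\le n).
\]
The function $Y$ in~\eqref{eqn::Y} solves $Y'=\mathcal JY$ and has the required monodromy. Apply Lemma~\ref{lem::deformation} with $X$ equal to a constant near the $j$-th disc and to zero near the others. The flow translates $z_j$ and preserves $\rho$. By Stokes' formula, the integral of $\frac1\pi\db\tr(J^2)$ over the disc is $\Res_{z_j}\tr(\mathcal J^2)$. Hence
\[
\ud\log\tau_\HH=\Re\sum_{j=1}^n\Res_{z_j}\tr(\mathcal J^2)\,\ud z_j=\frac12\sum_{j=1}^{2n}\Res_{z_j}\tr(\mathcal J^2)\,\ud z_j,
\]
which is~\eqref{eqn::JMU}.
\medbreak
Finally, let $z_j\to x_j\in\R$. Put $r_j=\Im z_j/2$ and $y=\max_j\Im z_j$. Fix $s>0$ such that the half-discs $D_j=\HH\cap B(x_j,4s)$ are disjoint. We use a gauge in which $A_{\bs r}=0$ outside $\bigcup_jB(x_j,s)$. In that region the integrand of $\LI_{A_{\bs r}}$ is non-negative, $h$ is holomorphic, and $u_{\HH,A_{\bs r}}(z)\le Cy\Im z$. By Lemma~\ref{lem::max}, both $Q_0-\Id$ and $\nabla Q_0$ are $O(y)$ on $\{2s\le|z-x_j|\le3s\}$, where $Q_0=(h^*h)^{-1}$ is the optimizer. Cut off $\log Q_0$ across these half-annuli, and then near $\R$ as in the proof of Proposition~\ref{prop::dirichlet}. Together with monotonicity, this gives
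\[
S_\HH(A_{\bs r})-O(y^2)\le\sum_jS_{D_j}(A_{\bs r})\le S_\HH(A_{\bs r}).
\]
We conclude by~\eqref{eqn::abelian} with $n=1$, since $\CR(z_j,D_j)/(2\Im z_j)\to1$.
\end{proof}

\subsection{Separating the marked points}
\paragraph*{Two-valued sets.}
Couple $\Gamma$ with a GFF of covariance $G_D$, for which the height gap is $\pi$. Let $\mathsf A$ be its two-valued set with boundary values $\pm\pi/2$. Iterate $\mathsf A$ in every complementary component. Let $\Omega^m(z)$ be the component of $z$ after $m$ iterations, and let $\LF_m$ be the $\sigma$-field generated by these iterations and their boundary values. We use the following facts from~\cite[Section~6]{ASW}, see also~\cite{AS}.
\begin{itemize}
\item[(T1)] The set $\mathsf A$ is the closure of a sequence of level lines. The first is an $\SLE_4(-1;-1)$ between two arbitrarily chosen boundary points, and it almost surely avoids any other given boundary point. While these curves are drawn, the conditional means $X_t(z)$ of the field are continuous martingales in $[-\pi/2,\pi/2]$, started at $0$ and ending at $\pm\pi/2$. They satisfy $\ud\langle X(z)\rangle_t=-\ud\log\CR_t(z)$ and $\ud\langle X(z),X(w)\rangle_t=-\ud G_t(z,w)$, where $\CR_t$ and $G_t$ refer to the unexplored set.
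\item[(T2)] The boundary values on $(\Omega^m(z))_m$ form a simple random walk with steps $\pm\pi/2$. The loops of $\Gamma$ around $z$ are the curves $\partial\Omega^m(z)$ at the times when this walk reaches a point of $\pi\Z$ different from the last one visited. For even $m$ and given $\LF_m$, the loops not yet found form independent nested $\CLE_4$'s in the components of step $m$.
\end{itemize}
Let $M$ be the first even $m$ such that $\Omega^m(z_1),\dots,\Omega^m(z_n)$ are distinct. Set
\[
\Omega_j=\Omega^M(z_j),\qquad\varrho_j=\CR(z_j,\Omega_j)\le\CR(z_j,D).
\]
Let $\Gamma^M$ be the set of loops found by step $M$. Finitely many of them surround a marked point. The next lemma uses cosine martingales, in the spirit of the estimates of~\cite{SSV}.

\begin{lemma}\label{lem::moment}
The time $M$ is finite almost surely, and $\E[\prod_j\varrho_j^{-p}]<\infty$ for every $p\in(0,1/2)$.
\end{lemma}
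\begin{proof}
Fix $b\in(0,1)$ with $p'=b^2/2>p$. During the exploration in (T1), consider
\[
\prod_j\Big(\cos(bX_t(z_j))\,\CR_t(z_j)^{-p'}\Big)\times\exp\Big(b^2\tan^2(b\pi/2)\sum_{i<j}G_t(z_i,z_j)\Big).
\]
Each factor in the product over $j$ is a positive local martingale. By It\^o's formula, the relative drift of the whole expression is
\[
b^2\sum_{i<j}\Big(\tan(bX_t(z_i))\tan(bX_t(z_j))-\tan^2(b\pi/2)\Big)\big(-\ud G_t(z_i,z_j)\big)\le0 .
\]
So it is a positive supermartingale. We apply Fatou's lemma to each iteration, noting that $\cos(bX_t)\ge\cos(b\pi/2)$ and $0\le G_t\le G_D$. This gives $C=C(b,D,\bs z)$ such that
\begin{equation}\label{eqn::growth}
\E\Big[\prod_j\CR(z_j,\Omega^m(z_j))^{-p'}\Big]\le C^{m+1}\qquad\text{for all }m.
\end{equation}

Next, we show that $\PP[M\ge m]$ decays faster than any exponential. Let $q(g)$ be the supremum, over pairs of points with Green's function at most $g$, of the probability that $\mathsf A$ does not separate them. Place the two points at $\pm s$ in $\U$. The level line from $-\ii$ to $\ii$ avoids $\pm1$, so it separates them with probability tending to one as $s\to1$. Thus $q(g)\to0$ as $g\to0$. By~\eqref{eqn::koebe},
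\[
\PP[\Omega^{2m}(z_i)=\Omega^{2m}(z_j)]\le\PP\big[\CR(z_i,\Omega^m(z_i))>g^2|z_i-z_j|\big]+q(g)^m .
\]
The decrements of $\log\CR(z_i,\Omega^m(z_i))$ are independent copies of a positive variable $\mathsf T'$. Hence the first term is at most $C(g,\lambda)\,\E[\ee^{-\lambda\mathsf T'}]^m$ for every $\lambda>0$. Taking $g$ small and $\lambda$ large gives the claimed decay.

By H\"older's inequality and~\eqref{eqn::growth}, we get $\E[\prod_j\varrho_j^{-p}]\le\sum_mC^{(m+1)p/p'}\,\PP[M=m]^{1-p/p'}<\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm::tau}}
We first give a formula for the tau function that involves no cutoff. Fix $r_0>0$ such that the discs $\overline B(z_j,r_0)$ are disjoint and contained in $D$.

\begin{proposition}\label{prop::representation}
We have
\[
\tau_D(\bs z;\rho)=\E\Big[\prod_{\ell\in\Gamma^M}\tfrac12\tr\rho(\ell)\;\prod_{j=1}^n\varrho_j^{-2\theta_j^2}\Big].
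\]
\end{proposition}
\begin{proof}
Take all radii equal to $r<r_0$, and let $V$ be the union of the components of step $M$. We apply Theorem~\ref{thm::wilson} in $D$ and, by (T2), in each component of $V$. This gives
\[
\tau_D(\bs z;\rho)=\E\Big[\prod_j(c_\chi r)^{-2\theta_j^2}\;\ee^{-S_V(A_{\bs r})}\prod_{\ell\in\Gamma^M}w_{A_{\bs r}}(\ell)\Big].
\]
As soon as $\overline B(z_j,r)\subset\Omega_j$ for all $j$, the integrand equals the one in the statement, by~\eqref{eqn::abelian} with $n=1$. To dominate it, set $d_j=\min(r_0,\varrho_j/4)$. By monotonicity, $S_V\ge\sum_jS_{B(z_j,d_j)}$. Moreover $\exp(-S_{B(z_j,d_j)}(A_{\bs r}))\le(r/d_j)^{2\theta_j^2}$, by~\eqref{eqn::abelian} if $r<d_j$ and trivially otherwise. So the integrand is bounded by $C\prod_jd_j^{-2\theta_j^2}$. This is integrable by Lemma~\ref{lem::moment}, as $2\theta_j^2<1/2$. It remains to let $r\to0$.
\end{proof}

Let $N(t)$ be the number of points in $(0,t)$ of a renewal process with step $\mathsf T$, and let $N(t)=0$ for $t\le0$. Set $k_\theta(t)=\E[\cos(2\pi\theta)^{N(t)}]$, with $0^0=1$.

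\begin{lemma}\label{lem::renewal}
For $\theta\in[0,1/2)$, the function $\ee^{2\theta^2t}k_\theta(t)$ is bounded on $\R$ and tends to $\tan(\pi\theta)/(\pi\theta)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
The case $\theta=0$ is trivial. For $\theta>0$ and $s>0$, we sum over the values of $N(t)$ and use (C2) to get
\[
\int_0^\infty\ee^{-st}k_\theta(t)\,\ud t=\frac{\cosh(\pi\sqrt{2s})-1}{s\big(\cosh(\pi\sqrt{2s})-\cos(2\pi\theta)\big)}=\sum_{m\in\Z}\frac{\tan(\pi\theta)}{\pi(\theta+m)}\,\frac1{s+2(\theta+m)^2}.
\]
The second equality is the partial fraction expansion of a meromorphic function that has simple poles at $-2(\theta+m)^2$ and is $O(1/|s|)$ on the circles $|s|=2m^2$. Inverting the Laplace transform, we find
\[
k_\theta(t)=\sum_{m\in\Z}\frac{\tan(\pi\theta)}{\pi(\theta+m)}\,\ee^{-2(\theta+m)^2t},\qquad t>0 .
\]
The term $m=0$ dominates as $t\to\infty$. Since $|k_\theta|\le1$, the lemma follows.
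\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::tau}]
A loop in $\Omega_j$ has weight $\cos(2\pi\theta_j)$ if it surrounds $z_j$, and weight one otherwise. By (T2) and (C2),
\[
\E\Big[\prod_{\ell\in\Gamma_\eps}\tfrac12\tr\rho(\ell)\,\Big|\,\LF_M\Big]=\prod_{\ell\in\Gamma^M\cap\Gamma_\eps}\tfrac12\tr\rho(\ell)\;\prod_{j=1}^nk_{\theta_j}\big(\log(\varrho_j/\eps)\big).
\]
We have $\Gamma^M\subset\Gamma_\eps$ once $\eps<\min_j\varrho_j$. Multiply both sides by $\eps^{-2\sum_j\theta_j^2}$. By Lemma~\ref{lem::renewal}, the right-hand side converges and is bounded by $C\prod_j\varrho_j^{-2\theta_j^2}$. Lemma~\ref{lem::moment} allows us to take expectations, and Proposition~\ref{prop::representation} gives~\eqref{eqn::tau}.
\end{proof}

\section{Spin correlations: proof of Theorem~\ref{thm::potts}}\label{sec::potts}
The event $E^\eps(\LP)$ involves Euclidean discs instead of conformal radii, so we need a one-point estimate. This change of cutoff also produces a non-explicit constant in~\cite{AL}.

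\begin{lemma}\label{lem::one_point}
Let $\ell_1,\ell_2,\dots$ be the successive loops around a point $z\in D$.
\begin{itemize}
\item There is a universal $c_*\in(0,\infty)$ such that $\eps^{-1/8}\,\PP[\dist(z,\ell_1)\le\eps]\to c_*\CR(z,D)^{-1/8}$ as $\eps\to0$.
\item Let $D=\U$, $z=0$ and $s\in(0,1)$. The probability that no loop contained in $B(0,s)$ surrounds $\overline B(0,\eps)$ is at most $C(s)\eps^{1/8}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $p(\eps)=\PP[\dist(0,\ell_1)\le\eps]$ in $\U$, and let $f(t)=\ee^{t/8}p(\ee^{-t})$ for $t\in\R$. By~\eqref{eqn::koebe} and Lemma~\ref{lem::renewal} with $\theta=1/4$, the function $f$ is bounded, and it is bounded away from zero for $t\ge0$. By Koebe's distortion theorem, there are universal constants $C$ and $x_0<\min(1/4,1/(2C))$ such that, in any domain,
\begin{equation}\label{eqn::distortion}
p(x-Cx^2)\le\PP[\dist(z,\ell_1)\le\eps]\le p(x+Cx^2)\qquad\text{if }x=\eps/\CR(z,D)\le x_0 .
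\end{equation}
For the first item, it thus suffices to show that $f$ has a limit at $+\infty$.

In $\U$, the variable $\mathsf T''=-\log\CR(0,\Omega^2(0))$ is the sum of two independent Brownian exit times from $(-\pi/2,\pi/2)$. Hence $\nu(\ud t)=\frac12\ee^{t/8}\PP[\mathsf T''\in\ud t]$ is a probability measure with a bounded, exponentially decaying density. With probability $1/2$, independently of $\Omega^2(0)$, we have $\ell_1=\partial\Omega^2(0)$. Otherwise, $\ell_1$ is the first loop of a $\CLE_4$ in $\Omega^2(0)$. With~\eqref{eqn::distortion}, this gives $|f-\nu*f|\le\nu*g$, where, writing $x=\ee^{-t}$,
\[
g(t)=x^{-1/8}\big(p(x+Cx^2)-p(x-Cx^2)\big)\ \text{ if }x\le x_0,\qquad g(t)=2x^{-1/8}\ \text{ if }x>x_0 .
\]
By Fubini's theorem, $\int g\le C'(1+\E[\dist(0,\ell_1)^{7/8}])<\infty$. So the suprema of $\nu*g$ over the intervals $[m,m+1]$ are summable. As $f-\nu*f$ is continuous almost everywhere, it is directly Riemann integrable. Since $f$ is bounded and vanishes at $-\infty$, we have $f=\sum_{m\ge0}\nu^{*m}*(f-\nu*f)$. The key renewal theorem~\cite[Chapter~XI]{Fel} shows that $f$ converges.
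\medbreak
For the second item, put $\ell_0=\partial\U$. Let $k$ be the last index such that $\ell_k$ surrounds $\overline B(0,\eps)$. On the event in question, $\ell_k\not\subset B(0,s)$ and $\dist(0,\ell_{k+1})\le\eps$. The probability is therefore at most
\[
C\eps^{1/8}\sum_{k\ge0}\E\big[\CR(0,\ell_k)^{-1/8};\ \ell_k\not\subset B(0,s)\big].
\]
Let $\mathsf T_0$ be the last zero before $\mathsf T$ of the Brownian motion in (C2). By the main theorem of~\cite{ALS}, the pair formed by $2\pi$ times the extremal distance from $\ell_{i-1}$ to $\ell_i$ and by the corresponding decrement of $\log\CR$ has the law of $(\mathsf T_0,\mathsf T)$. These pairs are independent for different $i$. If $\ell_k\not\subset B(0,s)$, then the first coordinates for $i\le k$ add up to at most some $C_s$, by the superadditivity of extremal distance and Gr\"otzsch's theorem. So the $k$-th term is at most $\ee^{\lambda C_s}\E[\ee^{\mathsf T/8-\lambda\mathsf T_0}]^k$ for every $\lambda>0$. The variable $\mathsf T-\mathsf T_0$ is the hitting time of $\pi$ by a three-dimensional Bessel process, and has exponential moments of every order below $1/2$. Hence $\E[\ee^{\mathsf T/8-\lambda\mathsf T_0}]<1$ for large $\lambda$, and the series converges.
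\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::potts}]
Let $\mathcal L$ be the finite set of loops of $\Gamma^M$ that surround a marked point, together with one auxiliary loop $\ell_0$ that is parallel to $\partial D$ and surrounds these loops and $\bs z$. The set $\mathcal L$ cuts $\inte\ell_0$ into regions. The depth of a region is the number of loops of $\mathcal L\setminus\{\ell_0\}$ around it. Let $\LP_M$ be the partition of the marked points according to their regions, and let $\mathrm{Odd}$ be the event that all of them lie at odd depth.

First, we compute $\Psi_D$. Condition on $\LF_M$, and take $\eps$ so small that $\overline B(z_j,\eps)\subset\Omega_j$ for all $j$. Only one gasket meets $\Omega_j$ without being contained in it, namely the gasket of the innermost loop of $\Gamma^M\cup\{\partial D\}$ around $z_j$. It meets $\overline B(z_j,\eps)$ if and only if the first loop around $z_j$ in $\Omega_j$ does. Since $\LP$ has no singletons, the first item of Lemma~\ref{lem::one_point} gives
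\[
\eps^{-n/8}\,\PP[E^\eps(\LP)\,|\,\LF_M]\to c_*^n\,\mathbf 1\{\mathrm{Odd},\ \LP_M=\LP\}\prod_j\varrho_j^{-1/8}.
\]
For every $\eps<r_0$, the event $E^\eps(\LP)$ implies, for each $j$, that no loop in $\Omega_j\cap B(z_j,r_0)$ surrounds $\overline B(z_j,\eps)$. Let $\psi_j:\U\to\Omega_j$ be conformal with $\psi_j(0)=z_j$. By Koebe's theorems, $\psi_j(B(0,s))\subset B(z_j,r_0)$ for a deterministic $s>0$, and $\overline B(z_j,\eps)\subset\psi_j(\overline B(0,4\eps/\varrho_j))$ if $4\eps<\varrho_j$. By the second item of Lemma~\ref{lem::one_point}, the left-hand side above is at most $C\prod_j\varrho_j^{-1/8}$. By Lemma~\ref{lem::moment}, the limit~\eqref{eqn::Psi} exists and
\begin{equation}\label{eqn::Psi_formula}
\Psi_D(\LP;\bs z)=c_*^n\,\E\Big[\mathbf 1\{\mathrm{Odd},\ \LP_M=\LP\}\prod_j\varrho_j^{-1/8}\Big].
\end{equation}

Next, we claim that
\begin{equation}\label{eqn::quaternion}
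2^{-n}\sum_{\bs e}\prod_{\ell\in\mathcal L}\tfrac12\tr\rho_{\bs e}(\ell)=\mathbf 1\{\mathrm{Odd},\ \LP_M\text{ neutral}\}.
\end{equation}
Write $\rho_+$ for $\rho_{\bs e}$ when all $e_j=1$. The claim follows from three observations.
\begin{itemize}
\item The matrix $\rho_{\bs e}(\ell)$ is $\rho_+(\ell)$ times the product of the signs $e_j$ of the points surrounded by $\ell$. The average over $\bs e$ vanishes unless each point is surrounded by an even number of loops of $\mathcal L$. As $\ell_0\in\mathcal L$, this is the event $\mathrm{Odd}$.
\item The representation $\rho_+$ takes values in the quaternion group $\{\pm\Id,\pm\ii\sigma_\alpha\}$, whose quotient by $\pm\Id$ is $(\Z/2\Z)^2$. Thus $\rho_+(\ell)=\pm\Id$ if $\ell$ surrounds a neutral set, and $\tr\rho_+(\ell)=0$ otherwise. All loops of $\mathcal L$ surround neutral sets if and only if $\LP_M$ is neutral.
\item Suppose that $\mathrm{Odd}$ holds and $\LP_M$ is neutral. A region of even depth contains no marked point, so the matrices $\rho_+(\ell)=\pm\Id$ of its boundary loops have product $\Id$. Each loop of $\mathcal L$ bounds exactly one such region. Hence $\prod_{\ell\in\mathcal L}\frac12\tr\rho_+(\ell)=1$.
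\end{itemize}
Finally, sum~\eqref{eqn::Psi_formula} over the neutral partitions, which have no singletons, and plug in~\eqref{eqn::quaternion}. The loop $\ell_0$ contributes $\frac12\tr\rho_{\bs e}(\gamma_1\cdots\gamma_n)$. Proposition~\ref{prop::representation} with $\theta_j=1/4$ then gives~\eqref{eqn::potts}.
\end{proof}

\appendix
\section{Calculation for Lemma~\ref{lem::calculus}}\label{app::calculation}
Let $a=h^{-1}\db h$, and set $j=\partial Q\,Q^{-1}$ and $b=Qa^*Q^{-1}$. Since $\partial(h^*)(h^*)^{-1}=a^*$, the function $J$ associated with $hQh^*$ is $\partial h\,h^{-1}+h(j+b)h^{-1}$. Using $\db(\partial h\,h^{-1})=h(\partial a)h^{-1}$, we get
\begin{equation}\label{eqn::app_curvature}
h^{-1}(\db J)h=\partial a+\db(j+b)+[a,j+b].
\end{equation}
For $Q=\Id$, this is the first identity in~\eqref{eqn::curvature}.

Next, replacing $h$ by $hg$ with $g\in\SU(2)$ changes neither $H$ nor $\|K\|$. To prove~\eqref{eqn::first_variation} and the inequality in~\eqref{eqn::curvature}, we may therefore take
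\[
h=\begin{pmatrix}\ee^{\phi/2}&\ee^{-\phi/2}v\\0&\ee^{-\phi/2}\end{pmatrix},\qquad
a=\begin{pmatrix}\db\phi/2&\beta\\0&-\db\phi/2\end{pmatrix},\qquad\beta=\ee^{-\phi}\db v .
\]
The matrix $K$ is Hermitian and traceless, with
\[
K_{11}=\partial\db\phi+|\beta|^2,\qquad K_{12}=\partial\beta-\beta\,\partial\phi .
\]
In particular $\Delta\phi\le4K_{11}\le4\|K\|$. Integrating by parts in~\eqref{eqn::energy_def}, we obtain
\[
\pi\dot\LE=-\int\Big(2\dot\phi\,K_{11}+2\Re\big(\ee^{-\phi}\,\overline{\dot v}\,K_{12}\big)\Big)=-\int\tr(LK),\qquad
L=\begin{pmatrix}\dot\phi&\ee^{-\phi}\dot v\\ \ee^{-\phi}\overline{\dot v}&-\dot\phi\end{pmatrix}=h^{-1}\dot H(h^*)^{-1}.
\]
Since $\tr(LK)=\tr(\dot HH^{-1}\db J)$, this proves~\eqref{eqn::first_variation}.

Finally, both sides of~\eqref{eqn::PW} vanish at $Q=\Id$, so it suffices to compare their derivatives along the path $t\mapsto\exp(t\log Q)$. Put $\xi=\dot QQ^{-1}$, which vanishes on $\partial\U$. The variations of $j$, of $Q^{-1}\db Q$ and of $b$ are $\partial\xi+[\xi,j]$, $Q^{-1}(\db\xi)Q$ and $[\xi,b]$. By~\eqref{eqn::first_variation} and integration by parts,
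\[
\pi\dot\LI_A=\int\tr\Big(-\xi\,\db j+a\big(\partial\xi+[\xi,j]\big)+b\,\db\xi+a[\xi,b]\Big)=-\int\tr\Big(\xi\big(\partial a+\db(j+b)+[a,j+b]\big)\Big).
\]
By~\eqref{eqn::first_variation} and~\eqref{eqn::app_curvature}, this is also $\pi$ times the variation of $\LE(hQh^*)$. This proves~\eqref{eqn::PW}.

\end{document}
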